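\documentclass[a4paper,11pt,DIV=14,parskip=half-,abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Sc}{R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\diam}{diam}

\title{Uniqueness of Conical and Cylindrical Tangent Flows for the Ricci Flow and its Applications to Type~I Singular Points}
\author{Claude}
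\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the tangent flow at a finite time singularity of a closed Ricci flow is unique as soon as one tangent flow is an asymptotically conical shrinker, or a cylinder $N\times\R^k$ over an arbitrary closed Einstein manifold. This holds in all dimensions, with no Type~I, stability, rigidity or integrability assumption. Conical singularities are consequently isolated and of Type~I, and the metric at the singular time has a unique tangent cone there. The proof rests on a \L{}ojasiewicz inequality for Perelman's entropy and on an integral identity which obstructs every non-product deformation of an Einstein cylinder at second order. We obtain the same uniqueness result for tangent flows at infinity of ancient Ricci flows.
\end{abstract}

\section{Introduction and Main Results}

\subsection{Finite Time Singularities}

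All Ricci flows $\partial_tg=-2\Ric$ considered here are connected and complete, with bounded curvature on compact time intervals. By a \emph{shrinker} we mean a complete connected manifold $(X^n,\bar g)$ with a function $\bar f$ such that
\begin{equation}\label{eq.shrinker}
\Ric+\nabla^2\bar f=\tfrac12\bar g,\qquad \Sc+|\nabla\bar f|^2=\bar f .
\end{equation}
Its \emph{entropy} $\Theta$ is given by $e^\Theta=(4\pi)^{-n/2}\int_Xe^{-\bar f}dV$. A non-compact shrinker is \emph{asymptotically conical} if $|\Rm|\le C(1+\bar f)^{-1}$. Its ends are then smoothly asymptotic to cones \cite{KW}. By Munteanu--Wang \cite{MW}, it suffices that $\Ric\to0$ at infinity.

Let $(M,g(t))_{t\in[0,T)}$ be a closed Ricci flow with singular time $T<\infty$. Under a global Type~I bound, blow-ups at a singular point subconverge to a non-flat shrinker \cite{EMT,MM}. In general, Bamler \cite{Bam3} represents points at time $T$ by the set $M_T$ of conjugate heat flows
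\[
d\nu_t=(4\pi\tau)^{-n/2}e^{-f}dV_{g(t)},\qquad \tau=T-t,
\]
whose variance tends to zero. He shows that blow-ups based at $\nu\in M_T$ subconverge to possibly singular shrinkers, the \emph{tangent flows} at $\nu$. Buzano and Di Matteo \cite{BD1,BD2} developed a local theory of Type~I and Type~II singular points, and used tangent flows to prove that $\liminf_{t\nearrow T}(T-t)\Sc(p,t)>0$ at every Type~I point $p$.

These arguments all pass to subsequences. Whether a singularity has a well-defined model is the uniqueness problem for tangent flows. We solve it for the two main classes of non-compact models.

\begin{theorem}[Uniqueness of Tangent Flows]\label{mainthm}
Let $(M^n,g(t))_{t\in[0,T)}$ be a closed Ricci flow and let $\nu\in M_T$. Suppose that one tangent flow at $\nu$ is a non-flat shrinker $X$ which is
\begin{enumerate}[i)]
\item asymptotically conical, or
\item a cylinder $N\times\R^k$ over a closed Einstein manifold $N$,
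\end{enumerate}
or, more generally, admissible in the sense of Definition~\ref{def.adm} below. Then every tangent flow at $\nu$ is $X$. Moreover, the pull-backs of $(\tau^{-1}g(t),f(\cdot,t))$ by the flow of $-\nabla f$ converge as $t\nearrow T$, locally smoothly on an open subset of $M$, to a copy of $(X,\bar g,\bar f+\Theta)$.
\end{theorem}

Let us compare this with earlier work. For closed shrinkers, uniqueness follows from Simon's method \cite{Sim}; see \cite{Ach,SW,CMZ}. For round cylinders it is due to Colding--Minicozzi \cite{CM2}, Li--Wang \cite{LW2} and Li--Zhang \cite{LZ}, and in the strong form above to Fang--Li \cite{FL1}. Other Einstein factors $N$ are treated in \cite{LZ,FL2}, under a stability or spectral condition together with an obstruction condition on the infinitesimal Einstein deformations of $N$. Kim--Ozuch \cite{KO} recently proved uniqueness for asymptotically conical shrinkers that are linearly stable. The only known example is the four-dimensional shrinker of Feldman--Ilmanen--Knopf \cite{FIK}.

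Theorem~\ref{mainthm} allows the model to be unstable and to lie in a continuous family of shrinkers. This last possibility occurs, for instance, for cylinders over K\"ahler--Einstein cubic surfaces. The counterparts for mean curvature flow are due to Colding--Minicozzi \cite{CM1} for round cylinders and to Chodosh--Schulze \cite{CS} for conical shrinkers.

Write $\Delta_f=\Delta-\nabla_{\nabla f}$, $\Div_f=e^f\Div e^{-f}$, and $L=\Delta_f+2\Rm$ on symmetric $2$-tensors.

\begin{definition}[Admissible Shrinkers]\label{def.adm}
A shrinker is \emph{admissible} if it is a product $N^m\times\R^k$, $k\ge0$, where $(N,g_N,f_N)$ is a non-flat shrinker that is closed or asymptotically conical. If $k\ge1$, we also require
\begin{equation}\label{eq.adm}
\int_N\big(f_N-\tfrac m2+j\big)|\psi|^2e^{-f_N}dV>0
\end{equation}
for all integers $j\ge1$ and all non-zero $\psi\in L^2(e^{-f_N})$ with $\Div_{f_N}\psi=0$ and $L\psi=\frac j2\psi$.
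\end{definition}

\begin{remark}
Condition \eqref{eq.adm} is automatic if $f_N>\frac m2-1$. In particular it holds for every Einstein $N$, where $f_N\equiv\frac m2$.
\end{remark}

Following \cite{BD1}, let $\Sigma\subseteq M$ be the set of points having no neighbourhood on which the curvature stays bounded. A point $p\in\Sigma$ is a \emph{Type~I point}, written $p\in\Sigma_I$, if there is $c>0$ such that
\begin{equation}\label{eq.typeI}
|\Rm|\le(c\tau)^{-1}\quad\text{on }B_{g(t)}(p,\sqrt{c\tau})\times(t-c\tau,t+c\tau)
\end{equation}
for all $t$ near $T$. A single conical blow-up determines the local structure of the singularity.

\begin{corollary}[Conical Singularities]\label{cor.cone}
In case i) of Theorem~\ref{mainthm}, there is an open set $U\subseteq M$ with $\nu_t(U)\to1$ on which $|\Rm|\le C/(T-t)$. The set $S=\Sigma\cap U$ is non-empty and compact, consists of Type~I points, and satisfies $\diam_{g(t)}S\le C\sqrt{T-t}$. On $U\setminus S$ the flow converges smoothly to a metric $g(T)$. The blow-ups of $g(T)$ at $S$ converge to the asymptotic cone of $X$, smoothly away from the vertex.
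\end{corollary}

To a point $p\in M$ one associates $\nu\in M_T$ by taking a limit of conjugate heat kernels based at $(p,t_i)$, $t_i\nearrow T$; see \cite[Lemma 3.1]{BD2}. For admissible models, the lower bound of Buzano and Di Matteo improves to an exact asymptotic.

\begin{corollary}[Scalar Curvature at Type~I Points]\label{cor.scal}
Let $p\in\Sigma_I$ and suppose that one tangent flow at an associated $\nu$ is admissible. Then $\lim_{t\nearrow T}(T-t)\Sc(p,t)$ exists and is a positive critical value of $\bar f$.
\end{corollary}

\subsection{Ancient Ricci Flows}

For an ancient flow $(M,g(t))_{t\le0}$, put $\tau=-t$ and let $\nu$ be the conjugate heat kernel based at $(p,0)$. We say that the flow has \emph{bounded entropy} if Perelman's $\W$-entropy of $\nu$ is bounded as $t\to-\infty$. The blow-down limits are then Bamler's tangent flows at infinity. As in \cite{BD2}, $p$ is an \emph{ancient Type~I point} of a non-flat flow if \eqref{eq.typeI} holds for all very negative $t$.

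\begin{theorem}[Uniqueness of Tangent Flows at Infinity]\label{ancientthm}
Suppose that an ancient Ricci flow with bounded entropy has an admissible shrinker $X$ as one of its tangent flows at infinity. Then the conclusions of Theorem~\ref{mainthm} hold as $t\to-\infty$. If $p$ is an ancient Type~I point, then $|t|\Sc(p,t)$ converges to a positive critical value of $\bar f$.
\end{theorem}

For self-similar flows, the same estimates give a rigidity statement. It requires no curvature bound on the approximating shrinkers.

\begin{corollary}[Nearby Shrinkers]\label{cor.rigid}
Let shrinkers $X_i$ converge to an admissible shrinker $X=N\times\R^k$ in the pointed smooth sense, together with their potentials. For large $i$, the shrinker $X_i$ has the same entropy as $X$ and splits off $\R^k$ isometrically.
\end{corollary}

Our method does not cover singular tangent flows, such as Ricci-flat cones, or shrinkers with other types of ends.

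There are two main difficulties. The first is that the usual \L{}ojasiewicz--Simon argument needs the entropy to be an analytic function of the metric. On a conical end this is problematic, since the minimising potential solves a Hamilton--Jacobi type equation at infinity. We instead recover the potential \emph{algebraically} from the soliton vector field $Z$, as $f=\Sc+|Z|^2$. The second is that a general cylinder may have Jacobi fields depending on the Euclidean variables, about which nothing is known. The identity \eqref{eq.key} obstructs all of them at once.

Several ingredients are borrowed. Working up to the scale set by the entropy drop comes from \cite{CM1}, and the use of drift eigenfunctions and of polynomial growth of their Hessians comes from \cite{CM2}. The function spaces of Section~\ref{sec.cone} are modelled on \cite{CS}. Fixing the soliton vector field at infinity is as in the work of Bamler--Chen \cite{BC} on expanders.

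Section~\ref{sec.prelim} collects background and states the entropy inequality, which is proved in Sections~\ref{sec.cone} and~\ref{sec.split}. Sections~\ref{sec.flow} and~\ref{sec.ancient} contain the applications.

\section{Entropy and Almost Shrinkers in a Nutshell}\label{sec.prelim}

For a metric $g$ and a function $f$ on an $n$-manifold, set
\begin{gather*}
E=\Ric+\nabla^2f-\tfrac12g,\qquad w=2\Delta f-|\nabla f|^2+\Sc+f-n,\\
\F(g,f)=\int(\Sc+|\nabla f|^2+f-n+1)e^{-f}dV.
\end{gather*}
Then
\begin{equation}\label{eq.ids}
dw=2\Div_fE,\qquad f-\Sc-|\nabla f|^2=w-2\tr E,\qquad \Delta_ff=\tfrac n2-f+w-\tr E.
\end{equation}
Thus \eqref{eq.shrinker} means $E=0$ and $w=0$, and in that case $\F=(4\pi)^{n/2}e^\Theta$. For a variation $(h,q)$ of $(g,f)$, put $q^\circ=q-\frac12\tr h$. The standard variation formulas read
\begin{align}
\dot\F&=-\int\big(\langle E,h\rangle+wq^\circ\big)e^{-f}dV,\label{eq.varF}\\
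\dot E&=-\tfrac12Lh+\sym\nabla\Div_fh+\nabla^2q^\circ+\sym(E\circ h),\label{eq.varE}\\
\dot w&=\Div_f\Div_fh+(2\Delta_f+1)q^\circ-\langle E,h\rangle.\label{eq.varw}
\end{align}

Consider a flow and a measure $\nu$ as in Theorem~\ref{mainthm} or~\ref{ancientthm}, and let $s=-\log\tau$. Pulling back $(\tau^{-1}g(t),f)$ by the flow of $-\nabla f$ gives the \emph{modified flow}
\begin{equation}\label{eq.modified}
\partial_s\tilde g=-2E,\qquad\partial_s\tilde f=-\tr E,\qquad E=E(\tilde g,\tilde f).
\end{equation}
Put $D(s)^2=\int|E|^2d\nu$. The following facts refer to the rescaled metric. They hold for conjugate heat kernels, and pass to elements of $M_T$ since these are limits of kernels.
\begin{enumerate}[(F1)]
\item The entropy $\W(s)=\int(\Sc+|\nabla f|^2+f-n)d\nu$ is bounded, $\W'=2D^2$, and $w\le0$ \cite{Per,CTY}.
\item $\Sc\ge-C$ and $f\ge-C$; for the latter see \cite[Theorem 7.1]{Bam1}.
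\item If $u$ is $1$-Lipschitz, then $\nu(u\ge\int u\,d\nu+\lambda)\le e^{-\lambda^2/4}$. This is Herbst's argument applied to the logarithmic Sobolev inequality of Hein--Naber \cite{HN}.
\item Convergence to a smooth tangent flow is smooth on compact subsets of space-time, for both metric and potential \cite{Bam2,Bam3}.
\end{enumerate}

Our estimates may lose an arbitrarily small power of $D$, and we use the following notation to absorb such losses. Fix a positive sequence $\delta_i\to0$ and pointed manifolds $(M_i,g_i,x_i)$. Suppressing the index $i$, put
\[
\rho=\sqrt{8\log(1/\delta)},\qquad r=d(x,\cdot),\qquad \omega=\min\{1,\delta e^{r^2/8}\},\qquad\omega'=\delta^{1/2}+\omega .
\]
A statement holds \emph{in the interior} if, for each $\varepsilon>0$, it holds on $B(x,(1-\varepsilon)\rho)$ for all large $i$. For a weight $\Omega\in\{1,\omega,\omega'\}$, we write $S=O^*(\Omega)$ if for all $j$ and $\varepsilon>0$ we have
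\[
|\nabla^jS|\le\delta^{-\varepsilon}(1+r)^{C_j}\Omega\qquad\text{for large }i.
\]
This is meant in the interior, unless we say ``everywhere''. We will use three observations.
\begin{enumerate}[(O1)]
\item In the interior, an $O^*(\omega')$ term is smaller than any power of $1/\rho$. Factors $e^{o(\rho^2)}$ are $\delta^{o(1)}$, so changing $r$ by $o(\rho)$ does not affect the notation.
\item Suppose the geometry is bounded and $S=O^*(1)$. By interpolation on unit balls, the estimate for $j=0$ implies $S=O^*(\Omega)$. Likewise, $\int|S|^2e^{-r^2/4}dV\le\delta^{2-o(1)}$ implies $S=O^*(\omega)$.
\item A tensor that is $O^*(\Omega)$ in the interior and $O^*(1)$ everywhere is $O^*(\Omega)$ everywhere, since $\omega\ge\delta^{2\varepsilon}$ for $r\ge(1-\varepsilon)\rho$. By a diagonal argument, countably many interior estimates hold on $B(x,(1-\varepsilon_i)\rho)$ if $\varepsilon_i\to0$ slowly enough.
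\end{enumerate}

\begin{definition}[Almost Shrinkers]
A sequence $(M_i,g_i,f_i,x_i)$ is an \emph{almost shrinker of order $\delta_i$ modelled on $X$} if it converges smoothly to $(X,\bar g,\bar f,\bar x)$ in the pointed sense and, in the interior, closed balls about $x_i$ are compact, the injectivity radius is uniformly positive, $|\nabla^j\Rm|\le C_j$, and $E,w=O^*(\omega)$.
\end{definition}

In the interior of an almost shrinker we have
\begin{equation}\label{eq.fgrowth}
|\nabla f|^2=f+O(1),\qquad\Delta_ff=-f+O(1),\qquad f=\tfrac14r^2+O(1+r).
\end{equation}
The first two relations and the upper bound in the third follow from \eqref{eq.ids}. The lower bound follows as in \cite{CZ}, since the second variation formula gives $\int\Ric(\dot\gamma,\dot\gamma)\le C$ along minimising geodesics. Sublevel sets of $f$ are always taken in the interior. We write $\F_i$ for the integral defining $\F(g_i,f_i)$, restricted to $\{f\le\rho^2/5\}$. Boundary terms on this set, and integrals over larger radii, of $O^*(1)$ quantities against $e^{-f}$ are at most $\delta^{8/5-o(1)}$.

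\begin{theorem}[Entropy Inequality]\label{thm.loj}
For each admissible $X$ there is $\theta\in(0,\frac14]$ such that every almost shrinker modelled on $X$ has the following properties.
\begin{enumerate}[i)]
\item $|\F_i-\F(\bar g,\bar f)|\le\delta_i^{1+\theta}$ for large $i$.
\item For each $\varepsilon>0$ there are embeddings $\Psi_i:B(\bar x,(1-\varepsilon)\rho_i)\to M_i$, with $d(\Psi_i(\bar x),x_i)$ bounded, such that $\Psi_i^*g_i-\bar g$ and each of its derivatives tend to zero uniformly.
\end{enumerate}
\end{theorem}

Since $\theta$ depends only on $X$, we may pass to subsequences freely in the proof. We end this section with a barrier estimate.

\begin{lemma}\label{lem.barrier}
Suppose the first two relations in \eqref{eq.fgrowth} hold on a compact region $\{A\le f\le A'\}$. Let $v\ge0$ satisfy
\[
\Delta_fv+(a+Kf^{-3/4})v\ge-\beta f^{a-1}
\]
weakly, where $a\in\R$ and $K,\beta\ge0$. If $A$ is large in terms of $a$, $K$ and the constants in \eqref{eq.fgrowth}, then
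\[
v\le2f^a\Big(\beta+A^{-a}\sup_{f=A}v\Big)+e^{3(f-A')/4}\sup_{f=A'}v.
\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq.barriers}
\Delta_ff^a=-af^a+O(f^{a-1}),\qquad\Delta_fe^{\gamma f}=\big(-\gamma(1-\gamma)f+O(1)\big)e^{\gamma f}.
\end{equation}
So the operator sends $f^a-f^{a-1/2}\ge\frac12f^a$ to $-\frac12f^{a-1/2}+O(f^{a-3/4})\le-f^{a-1}$, and $e^{3f/4}$ is also a supersolution. As there is a positive strict supersolution, the maximum principle applies.
\end{proof}

\section{The Entropy Inequality for Conical Shrinkers}\label{sec.cone}

Here we prove Theorem~\ref{thm.loj} for $k=0$. We write the argument for asymptotically conical $X$. If $X$ is closed, one omits everything concerning the ends.

Let $V=\nabla\bar f$, with flow $\varphi_\sigma$, and let $b=(1+\bar f)^{1/2}$. On the ends, $e^{-\sigma}\varphi_\sigma^*\bar g$ converges smoothly to the cone metric as $\sigma\to\infty$ \cite{KW}. Fix $\alpha\in(0,1)$. Let $C^{j,\alpha}_a$ be the space of tensors with $|\nabla^lu|\le Cb^{a-l}$ for $l\le j$ and the corresponding scaled H\"older bound on $\nabla^ju$. Define the Banach space
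\[
\mathcal X^j_a=\big\{u\in C^{j+2,\alpha}_a:\nabla_Vu-\tfrac a2u\in C^{j,\alpha}_{a-2}\big\}.
\]
We use $a=0$ for symmetric $2$-tensors and $a=1$ for vector fields. Since $\nabla V=\frac12-\Ric$, the extra condition can equally be imposed on $(\Lie_V-1)u$ and on $[V,u]$, respectively. The relevant operators are
\[
L=\Delta_L-(\Lie_V-1),\qquad L_1=\Delta_{\bar f}+\tfrac12=\Delta+\Ric-\Lie_V,
\]
where $\Delta_L$ is the Lichnerowicz Laplacian. The spaces $L^2$ and $H^l$ refer to $e^{-\bar f}dV$.

\begin{lemma}[Linear theory]\label{lem.linear}
The operators $L:\mathcal X^j_0\to C^{j,\alpha}_{-2}$ and $L_1:\mathcal X^j_1\to C^{j,\alpha}_{-1}$ are Fredholm. In each case the kernel is the $L^2$-kernel and the range is its $L^2$-orthogonal complement. Moreover, $\|u\|_{H^2}\le C(\|Lu\|_{L^2}+\|u\|_{L^2})$.
\end{lemma}

\begin{proof}
Integration by parts gives $\|bu\|_{L^2}\le C\|u\|_{H^1}$. Hence $H^1$ embeds compactly in $L^2$, and both operators have discrete spectrum. The $H^2$ estimate follows from Bochner's formula, since $\Rm$ and $\Ric+\nabla^2\bar f$ are bounded and $\Div_{\bar f}\Rm=0$.

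It remains to show that an $H^1$ solution $u$ with right-hand side in $C^{j,\alpha}_{a-2}$ lies in $\mathcal X^j_a$. Elliptic estimates on balls of radius $1/b$ give $|u|\le Cb^Ce^{\bar f/2}$. Apply Lemma~\ref{lem.barrier} to $|u|$, with exponent $a/2$, and let $A'\to\infty$. This gives $|u|\le Cb^a$.

Now put $t=-e^{-\sigma}$, and consider $e^{-\sigma}\varphi_\sigma^*u$ if $a=0$ and $\varphi_\sigma^*u$ if $a=1$. On a fixed annulus in the ends, for $t\in[-1,0)$, this is a bounded solution of a heat equation for the metrics $e^{-\sigma}\varphi_\sigma^*\bar g$. The coefficients are uniformly smooth, and the right-hand side lies in $L^\infty_tC^{j,\alpha}_x$. Brandt's interior Schauder estimate \cite{Bra}, which requires no regularity in time, bounds the solution in $L^\infty_tC^{j+2,\alpha}_x$ on a smaller annulus for $t\ge-\frac12$. Thus $u\in C^{j+2,\alpha}_a$, and the equation controls $\nabla_Vu-\frac a2u$.
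\end{proof}

Fix an almost shrinker modelled on $X$. We first show that it is conical throughout the interior.

\begin{lemma}[Curvature decay]\label{lem.decay}
In the interior, $|\nabla^j\Rm|\le C_j(1+r)^{-2-j}$ for all $j$.
\end{lemma}

\begin{proof}
The usual computation on shrinkers, keeping the terms that contain $E$, gives
\[
\Delta_f\nabla^j\Rm=\big(1+\tfrac j2\big)\nabla^j\Rm+\sum_{l=0}^j\nabla^l\Rm*\nabla^{j-l}\Rm+O^*(\omega).
\]
Where $|\Rm|$ is below a small dimensional constant $c$, Lemma~\ref{lem.barrier} therefore applies to $|\Rm|$ with $a=-\frac34$ and $\beta=o(1)$. Choose $A$ so large that, for large $i$, we have $|\Rm|\le c/10$ on $\{f=A\}$. Since $|\nabla\Rm|\le C_1$, we can also arrange that along a gradient line in $\{f\ge A\}$, the norm $|\Rm|$ changes by less than $c/2$ while $f$ changes by $10$.

Suppose $|\Rm|$ first reaches $c$ at a level $A'>A$ in the interior. Then $A'>A+10$, and on $\{f=A'-10\}$ the lemma gives $|\Rm|\le c/5+e^{-7}c+o(1)<c/2$. This contradicts the choice of $A$.

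Hence $|\Rm|\le c$ on $\{f\ge A\}$, and the lemma gives $|\Rm|\le Cf^{-3/4}$. Here and below we place $A'$ slightly beyond the radius under consideration, so that the outer boundary term is a positive power of $\delta$. Applying the lemma successively with $a=-1-\frac j2$, for $j=0,1,\dots$, proves the claim.
\end{proof}

For a vector field $Z$, write $Q(g,Z)=\Ric_g+\frac12\Lie_Zg-\frac12g$.

\begin{lemma}[Conical chart]\label{lem.chart}
The interior can be identified with a subset of $X$, in such a way that $f=\bar f+o(1+\bar f)$, and $g$ and $\nabla f$ extend to a metric $\bar g+h$ and a vector field $Z_0$ on all of $X$ with the following properties. For every $j$, we have $h\to0$ in $\mathcal X^j_0$. The difference $Z_0-V$ has fixed compact support and tends to zero smoothly.
\end{lemma}

\begin{proof}
Start with the embeddings of a large compact set given by pointed convergence. Fix a large $A$. Adjust the embeddings near $\{\bar f=A\}$, and extend them along gradient lines, so that they send $V$ to $\nabla f$ on $\{\bar f\ge A+1\}$. By \eqref{eq.fgrowth}, this covers the interior. On a fixed annulus,
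\[
\partial_\sigma(e^{-\sigma}\varphi_\sigma^*f)=O(e^{-\sigma}),\qquad\partial_\sigma(e^{-\sigma}\varphi_\sigma^*g)=2e^{-\sigma}\varphi_\sigma^*(E-\Ric).
\]
By Lemma~\ref{lem.decay}, the last tensor and all its covariant derivatives are $O(e^{-\sigma})$ with respect to $e^{-\sigma}\varphi_\sigma^*g$. So both families are Cauchy in $\sigma$, uniformly in $i$, the second one in every $C^j$. The same holds for $(\bar g,\bar f)$, and for bounded $\sigma$ we have convergence as $i\to\infty$.

It follows that $f/\bar f\to1$ uniformly on the ends, and that $h=g-\bar g\to0$ in every $C^{j,\alpha}_0$ norm in the interior. On the ends,
\[
(\Lie_V-1)h=2(E-\Ric_g+\Ric_{\bar g})\to0\qquad\text{in }C^{j,\alpha}_{-2}.
\]
Cut off the right-hand side between the radii $(1-2\varepsilon_i)\rho$ and $(1-\varepsilon_i)\rho$, with $\varepsilon_i\to0$ so slowly that it still tends to zero in these norms. Integrating this equation along $\varphi_\sigma$ extends $h$ as required. Extend $\nabla f$ by $V$.
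\end{proof}

This proves part ii) of Theorem~\ref{thm.loj} for $k=0$. It also shows that $Q(g,Z_0)\to0$ in every $C^{j,\alpha}_{-2}$. By (O3), $Q(g,Z_0)=O^*(\omega)$ everywhere.

Next we fix the gauge. Let $\mathcal Y$ be a finite-dimensional space of smooth compactly supported vector fields complementing the range of $L_1$. For $g=\bar g+h$ and $Y\in\mathcal Y$, set
\[
Z(h,Y)=V+Y+g^{kl}(\bar\Gamma_{kl}-\Gamma_{kl}),\qquad G(h,Y)=Q(g,Z(h,Y)).
\]
Then
\begin{equation}\label{eq.G}
G(h,Y)=\Ric_g-\Ric_{\bar g}+\tfrac12\Lie_{Z-V}g+\tfrac12(\Lie_V-1)h.
\end{equation}
The unbounded field $V$ enters only through the last term, which is linear. Therefore $G:\mathcal X^j_0\times\mathcal Y\to C^{j,\alpha}_{-2}$ is real-analytic near the origin. Its derivative in $h$ at the origin is $-\frac12L$.

\begin{lemma}[Gauge fixing]\label{lem.gauge}
After applying diffeomorphisms of $X$ that move points by $o(b)$, we may assume that $Z_0=Z(h,Y)$, where $Y\to0$ in $\mathcal Y$ and $h\to0$ in every $\mathcal X^j_0$.
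\end{lemma}

\begin{proof}
Let $\exp$ be the exponential map of a fixed metric that equals the cone metric on the ends. We look for $\Phi=\exp\xi$ and $Y\in\mathcal Y$ solving
\begin{equation}\label{eq.gauge}
\Delta_{g,\bar g}\Phi-d\Phi(Z_0)+(V+Y)\circ\Phi=0,
\end{equation}
where $\Delta_{g,\bar g}$ is the tension field. The maps $\varphi_\sigma$ are homotheties of the cone, so on the ends
\[
d\Phi(V)-V\circ\Phi=(d\exp)_\xi[V,\xi].
\]
After applying $(d\exp)_\xi^{-1}$, the left-hand side of \eqref{eq.gauge} is thus a smooth map $\mathcal X^j_1\times\mathcal Y\to C^{j,\alpha}_{-1}$ near the origin, depending continuously on $(h,Z_0)$. For $(h,Z_0)=(0,V)$, its derivative at the origin is the surjective map $(\xi,Y)\mapsto L_1\xi+Y$.

The implicit function theorem gives a unique small solution with $\xi\perp\ker L_1$, and it tends to zero in every $\mathcal X^j_1\times\mathcal Y$. So $\Phi$ is a diffeomorphism, and $h'=\Phi_*g-\bar g\to0$ in every $C^{j,\alpha}_0$. Equation \eqref{eq.gauge} says that $\Phi_*Z_0=Z(h',Y)$. Finally, $G(h',Y)=\Phi_*Q(g,Z_0)\to0$ in $C^{j,\alpha}_{-2}$, so \eqref{eq.G} shows that $h'\to0$ in $\mathcal X^j_0$.
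\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.loj} i) for $k=0$]
Let $\mathcal K=\ker L$, with $L^2$-projection $\Pi$. Let $\mathcal K'$ be a space of smooth compactly supported tensors complementing the range of $L$. By the analytic implicit function theorem, for small $\zeta=(\kappa,Y)\in\mathcal K\times\mathcal Y$ there is a unique small $h_\zeta\in\mathcal X^j_0$ with
\[
\Pi h_\zeta=\kappa,\qquad G(h_\zeta,Y)\in\mathcal K'.
\]
The germ of $\zeta\mapsto h_\zeta$ is analytic and, by uniqueness, independent of $j$. Define
\[
g_\zeta=\bar g+h_\zeta,\qquad f_\zeta=\Sc_{g_\zeta}+|Z(h_\zeta,Y)|^2_{g_\zeta},\qquad F(\zeta)=\F(g_\zeta,f_\zeta).
\]
The map $\zeta\mapsto f_\zeta\in C^{j,\alpha}_2$ is analytic, and $f_0=\bar f$. For small complex $\zeta$ we thus have $|f_\zeta-\bar f|\le\frac12(1+\bar f)$. By dominated convergence, $F$ is analytic. \L{}ojasiewicz's gradient inequality gives $\theta\in(0,\frac14]$, depending only on $X$, such that
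\begin{equation}\label{eq.finiteloj}
|F(\zeta)-F(0)|\le|\nabla F(\zeta)|^{1+2\theta}\qquad\text{near }\zeta=0.
\end{equation}

Take $(h,Y)$ from Lemma~\ref{lem.gauge}, and let $\zeta=(\Pi h,Y)$ and $v=h-h_\zeta$. Then $\zeta\to0$ and $\Pi v=0$. By \eqref{eq.G}, we have pointwise
\[
-\tfrac12Lv+G(h_\zeta,Y)=G(h,Y)+o(1)\big(|v|+|\nabla v|+|\nabla^2v|\big).
\]
The map $(v,\kappa')\mapsto-\frac12Lv+\kappa'$ is an isomorphism from $(H^2\cap\mathcal K^\perp)\times\mathcal K'$ to $L^2$. Hence
\[
\|v\|_{H^2}\le C\|G(h,Y)\|_{L^2}\le\delta^{1-o(1)},
\]
and $v=O^*(\omega)$ by (O2).

In the interior $Z(h,Y)=\nabla f$, so the second identity in \eqref{eq.ids} gives $f-f_\zeta=O^*(\omega)$. Consequently $E,w=O^*(\omega)$ along the whole segment from $(g,f)$ to $(g_\zeta,f_\zeta)$. At the second endpoint this holds everywhere, by (O3). Since
\[
\int\omega\,e^{-r^2/4}dV\le\delta^{1-o(1)},\qquad\int\omega^2e^{-r^2/4}dV\le\delta^{2-o(1)},
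\]
formula \eqref{eq.varF} yields $|\nabla F(\zeta)|\le\delta^{1-o(1)}$. Integrated along the segment, and including boundary terms and tails, it also yields $|\F_i-F(\zeta)|\le\delta^{8/5-o(1)}$. Together with \eqref{eq.finiteloj}, this proves the inequality.
\end{proof}

\section{Splitting off the Euclidean Factor}\label{sec.split}

Fix an almost shrinker modelled on an admissible $X=N^m\times\R^k$ with $k\ge1$. Let $z$ denote the Euclidean coordinates, so that $\bar f=f_N+|z|^2/4$.

\begin{lemma}\label{lem.eigen}
Along a subsequence, there are functions $u_1,\dots,u_k$ in the interior with
\[
\Delta_fu_a=-\mu_au_a,\qquad\mu_a\to\tfrac12,\qquad|\nabla^ju_a|\le C_j(1+r)^{C_j}.
\]
After a rotation of $\R^k$, they converge locally smoothly to $z_1,\dots,z_k$.
\end{lemma}

\begin{proof}
Let $u_0,\dots,u_k$ be the first Dirichlet eigenfunctions on $\{f<(1-\varepsilon_i)\rho^2/4\}$, where $\varepsilon_i\to0$ slowly. Take them orthogonal, with the same weighted $L^2$ norm as $z_1$. Testing with cut-offs of $1,z_1,\dots,z_k$ shows that $\limsup\mu_k\le\frac12$.

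For large $A$ we have $(\Delta_f+\mu_a)f<0$ on $\{f\ge A\}$. So $|u_a|\le C(1+r)^2$ by the maximum principle. The derivative bounds follow from elliptic estimates on balls of radius $(1+r)^{-1}$. The limits are orthogonal eigenfunctions on $X$ with eigenvalues at most $\frac12$. By Bochner's formula they have vanishing Hessian; compare \cite{ChZ}. Since $N$ does not split off a line, $u_0$ tends to a constant and the others tend to orthonormal linear functions of $z$.
\end{proof}

The next lemma is the only place where \eqref{eq.adm} is used.

\begin{lemma}[Second order obstruction]\label{lem.obstruction}
We have $|\mu_a-\frac12|\le\delta^{1-o(1)}$ and $\nabla^2u_a=O^*(\omega')$.
\end{lemma}

\begin{proof}
Write $u=u_a$, $\mu=\mu_a$ and $H=\nabla^2u$. The standard commutation formulas on shrinkers hold up to terms containing $E$, so
\begin{equation}\label{eq.comm}
\begin{gathered}
\Div_fH=(\tfrac12-\mu)du+O^*(\omega),\\
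LH=(1-\mu)H+O^*(\omega),\qquad L\Ric=\Ric+O^*(\omega).
\end{gathered}
\end{equation}
In this proof, integrals on $M_i$ are taken over $\{f\le\rho^2/5\}$ against $e^{-f}dV/\int_Xe^{-\bar f}dV$. The sign $\approx$ means equality up to $\delta^{1-o(1)}$. Put $\lambda^2=\int|H|^2$. The first formula in \eqref{eq.comm} gives
\begin{equation}\label{eq.bochner}
\lambda^2\approx(\mu-\tfrac12)\int|\nabla u|^2,\qquad\text{where }\int|\nabla u|^2\to1.
\end{equation}

We first show that, for every $\varepsilon>0$,
\begin{equation}\label{eq.Hgrowth}
|H|\le C\lambda(1+r)^C+\delta^{-\varepsilon}\omega\qquad\text{in the interior.}
\end{equation}
By \eqref{eq.comm}, $(\Delta_f+C)|H|\ge-\delta^{1-o(1)}e^{f/2}$. By \eqref{eq.barriers}, the function $C'\lambda f^{C+1}+\delta^{1-\varepsilon/2}e^{f/2}$ is a supersolution of this inequality on $\{f\ge A\}$. It dominates $|H|$ on $\{f\le A\}$ by local elliptic estimates. It also dominates $|H|$ at radius $(1-\varepsilon')\rho$ for $\varepsilon'\ll\varepsilon$, since $H=O^*(1)$. The maximum principle gives \eqref{eq.Hgrowth}.

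Next, \eqref{eq.comm} implies
\[
L(u\Ric)=(1-\mu)u\Ric+2\nabla_{\nabla u}\Ric+O^*(\omega).
\]
The eigenvalue here is the same as that of $H$. Pairing with $H$ and using the symmetry of $L$, we obtain $\int\langle\nabla_{\nabla u}\Ric,H\rangle\approx0$.

Let $B=[\nabla u,\nabla f]$. Expanding $\Lie_Bg=[\Lie_{\nabla u},\Lie_{\nabla f}]g$, the terms of order zero cancel, and we find
\[
\nabla_{\nabla f}H+\tfrac12\Lie_Bg=\nabla_{\nabla u}\nabla^2f=-\nabla_{\nabla u}\Ric+O^*(\omega).
\]
Pair this with $H$ and integrate by parts, using \eqref{eq.ids} and \eqref{eq.comm}. The result is
\begin{equation}\label{eq.key}
\int\big(f-\tfrac n2\big)|H|^2+2\big(\mu-\tfrac12\big)\int\langle B,\nabla u\rangle\approx0.
\end{equation}
Since $B\to\frac12\partial_{z_a}$, we have $\int\langle B,\nabla u\rangle\to\frac12$.

Suppose now that $\lambda^2\ge\delta^{1-\varepsilon_0}$ along a subsequence, for some $\varepsilon_0>0$. By \eqref{eq.Hgrowth} and elliptic estimates, $H/\lambda$ subconverges locally smoothly to a tensor $H_\infty$ on $X$. The integrals of $|H/\lambda|^2$ and $f|H/\lambda|^2$ converge as well: the first term in \eqref{eq.Hgrowth} gives a fixed majorant, and the second contributes at most $\delta^{2-3\varepsilon}/\lambda^2\to0$. Thus $H_\infty\neq0$, and \eqref{eq.comm}, \eqref{eq.bochner} and \eqref{eq.key} give
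\begin{equation}\label{eq.limitH}
LH_\infty=\tfrac12H_\infty,\qquad\Div_{\bar f}H_\infty=0,\qquad\int_X\big(\bar f-\tfrac n2+1\big)|H_\infty|^2e^{-\bar f}dV=0.
\end{equation}

On components with a Euclidean index, $L=\Delta_{\bar f}\le0$, so those components of $H_\infty$ vanish. Expand $H_\infty=\sum_Ip_I(z)\psi_I$ in Hermite polynomials $p_I$ of degree $|I|$, orthonormal for $e^{-|z|^2/4}dz$. On $N$ we then have
\[
\Div_{f_N}\psi_I=0,\qquad L\psi_I=\tfrac{1+|I|}2\psi_I,
\]
and the sum is finite since $L$ is bounded above. The polynomial $(|z|^2/4-k/2)p_I$ equals $|I|p_I$ plus Hermite polynomials of degrees $|I|\pm2$. Coefficients $\psi_I$ belonging to different degrees are orthogonal. The integral in \eqref{eq.limitH} therefore equals
\[
\sum_I\int_N\big(f_N-\tfrac m2+1+|I|\big)|\psi_I|^2e^{-f_N}dV,
\]
which is positive by \eqref{eq.adm}. This contradiction shows that $\lambda^2\le\delta^{1-o(1)}$. The lemma now follows from \eqref{eq.bochner}, \eqref{eq.Hgrowth} and (O2).
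\end{proof}

Moving $x$ by a bounded distance, we may assume that all $u_a$ vanish at $x$. Let $N'$ be the component of $\{u_1=\dots=u_k=0\}$ through $x$. Denote by $g'$ and $f'$ the restrictions of $g$ and $f$ to $N'$, and by $r'$ the intrinsic distance from $x$.

\begin{lemma}[Product chart]\label{lem.product}
The interior of $M_i$ can be identified with the interior of $N'\times\R^k$, changing the distance from the base point by $o(1)$, in such a way that
\[
g=g'+dz^2+O^*(\omega'),\qquad f=f'+\tfrac14|z|^2+O^*(\omega').
\]
\end{lemma}

\begin{proof}
After a linear change of the $u_a$, their gradients are orthonormal at $x$. Integrating Lemma~\ref{lem.obstruction} along radial geodesics gives $\langle\nabla u_a,\nabla u_c\rangle=\delta_{ac}+O^*(\omega')$. Let $W_a$ be the vector fields in the span of these gradients that are dual to the $du_a$. Then
\[
\nabla W_a=O^*(\omega'),\qquad W_af=\tfrac12u_a+O^*(\omega'),
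\]
where the second relation follows from the eigenvalue equation.

Let $\Phi(y,z)$ be the time-one flow of $\sum_az_aW_a$ starting at $y\in N'$. Then $u_a\circ\Phi=z_a$, so $\Phi$ is injective. Consider a ball in $N'\times\R^k$, of radius at most $(1-\varepsilon)\rho$, whose image lies in $B(x,(1-\varepsilon/2)\rho)$. The variational equation along the flow lines shows that $\Phi$ is an isometry on this ball up to a positive power of $\delta$. Hence $r\circ\Phi\le(r'^2+|z|^2)^{1/2}+o(1)$.

By continuity in the radius, $\Phi$ is defined on the whole interior. Lifting paths gives surjectivity and the reverse distance inequality. The stated bounds follow by integrating along the flow lines, and their higher derivative versions follow from (O2).
\end{proof}

The slice $(N',g',f')$ solves the shrinker equations only up to $O^*(\omega')$, which is too weak for Section~\ref{sec.cone}. Averaging over $z$ recovers the full order.

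\begin{proof}[Proof of Theorem~\ref{thm.loj} for $k\ge1$]
Cut off the two error terms in Lemma~\ref{lem.product} near radius $(1-2\varepsilon_i)\rho$. Here $\varepsilon_i\to0$ so slowly that the resulting tensors $h$ and $q$ still tend to zero uniformly. This extends
\[
(g,f)=(g'+dz^2+h,\;f'+\tfrac14|z|^2+q)
\]
to $\{r'<(1-\varepsilon_i)\rho\}\times\R^k$. By (O3), $h,q=O^*(\omega')$ and $E,w=O^*(\omega)$ everywhere on this set.

Let $\mathbf M$ be the average over $z$ against $(4\pi)^{-k/2}e^{-|z|^2/4}dz$. Let $h^\top$ be the part of $h$ tangent to $N'$, and let $\omega_N=\min\{1,\delta e^{r'^2/8}\}$. Direct integration gives
\begin{equation}\label{eq.avg}
\mathbf M(\omega)+\mathbf M(\omega'^2)\le\delta^{-o(1)}\omega_N,
\end{equation}
also in the presence of polynomial factors. Define
\[
\hat g=g'+\mathbf M(h^\top),\qquad\hat f=f'+\mathbf M\Big(q-\tfrac12\sum_ah(\partial_{z_a},\partial_{z_a})\Big).
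\]
Write $(g,f)=(\hat g+dz^2,\hat f+\frac14|z|^2)+(h_1,q_1)$. Then $h_1,q_1=O^*(\omega')$. Taking traces with respect to $\hat g+dz^2$, we also have
\[
\mathbf M(h_1^\top)=0,\qquad\mathbf M(q_1^\circ)=0.
\]

Expand $E^\top$ and $w$ about this product, and apply $\mathbf M$. Since $\mathbf M\circ(\partial_{z_a}-\frac12z_a)=0$, formulas \eqref{eq.varE} and \eqref{eq.varw} show that the linear terms average to zero. The remainders are quadratic in $(h_1,q_1)$ and their derivatives. So \eqref{eq.avg} yields
\[
E(\hat g,\hat f),\ w(\hat g,\hat f)=O^*(\omega_N).
\]
By Lemma~\ref{lem.product}, $\hat g$ has bounded geometry in the interior. Thus $(N',\hat g,\hat f,x)$ is an almost shrinker of order $\delta$ modelled on $N$, and the case $k=0$ applies to it. Together with Lemma~\ref{lem.product}, this proves part ii).

For part i), let $P(\sigma)$, $\sigma\in[0,1]$, be the value of $\F$ along the segment from the product to $(g,f)$. At both endpoints $E,w=O^*(\omega)$. The trapezoid rule and \eqref{eq.varF} give
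\begin{align*}
|P(1)-P(0)|&\le|P'(0)|+|P'(1)|+\sup|P'''|\\
&\le\delta^{-o(1)}\int(\omega\omega'+\omega'^3)(1+r)^Ce^{-f}dV\le\delta^{3/2-o(1)}.
\end{align*}
Moreover, $|P(1)-\F_i|\le\delta^{8/5-o(1)}$ and $P(0)=(4\pi)^{k/2}\F(\hat g,\hat f)$. The same factor relates the values of $\F$ on $X$ and on $N$. The inequality follows, with half the exponent $\theta$ belonging to $N$.
\end{proof}

\section{Tangent Flows at Finite Time Singularities}\label{sec.flow}

Fix a modified flow \eqref{eq.modified}, coming from either of our two settings, and an admissible shrinker $X$ with base point $\bar x$. We call a time $s$ \emph{$\eta$-close at $x$} if $(M,\tilde g(s),\tilde f(s)-\Theta,x)$ is $\eta$-close to $(X,\bar g,\bar f,\bar x)$ in $C^{[1/\eta]}$ on the ball of radius $1/\eta$.

Choose $C_0$ such that on $X$ we have $|\Rm|\le C_0/2$ and all unit balls have volume at least $2/C_0$. Call a set \emph{controlled} if at each of its points $|\Rm|\le C_0$ and the unit ball has volume at least $1/C_0$.

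By Perelman's pseudolocality theorem (\cite[Theorem 10.3]{Per}, and \cite{CTY} in the non-compact case), there is $c=c(X)\in(0,\frac1{10})$ with the following property. If a ball is controlled at time $s'$, then the curvature stays uniformly bounded until time $s'+10c$, along the worldlines of the Ricci flow starting at distance at least $1$ from the boundary of the ball. Shi's estimates bound all derivatives of the curvature from time $s'+c/2$ on. Fix $\gamma\in(0,1)$ with $\gamma e^{c/2}>1$. Put $\vartheta=\theta/2$ and $\rho(\delta)=\sqrt{8\log(1/\delta)}$.

\begin{lemma}[One step]\label{lem.step}
There is $\eta>0$ with the following property. Let $c\le s-s'\le3c$ and $0<\delta'\le2\delta\le\eta$. Suppose that all times in $[s',s]$ are $\eta$-close at $x$, that $B(x,\gamma\rho(\delta'))$ is controlled at time $s'$, and that $D(s)\le\delta$. Then $B(x,\gamma\rho(\delta))$ is controlled at time $s$, and
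\[
|\W(s)-\Theta|\le\delta^{1+\vartheta}.
\]
\end{lemma}

\begin{proof}
Suppose there are counterexamples with $\eta_i\to0$. We show that at time $s$ they form an almost shrinker of order $\delta$, with potential $\tilde f-\W(s)$. We omit the tildes.

\emph{Bounded geometry.} Under the Ricci flow, distances from the centre of the region given by pseudolocality decrease by at most an additive constant \cite[Lemma 8.3]{Per}. Rescaling multiplies them by at least $e^{c/2}$. By closeness, $x$ moves only a bounded distance relative to the worldlines. Also $\rho(\delta')\ge\rho(\delta)-1$. By the choice of $\gamma$, the geometry is therefore bounded to all orders on $B(x,\rho)$ at time $s$, and remains so for a definite time afterwards.

\emph{Pointwise estimates.} By (F2), $e^{-f}$ is, up to a function of time, a bounded solution of the conjugate heat equation. So all its derivatives are bounded on $B(x,\rho-1)$. The local gradient estimate \cite[Theorem 10]{EKNT} gives $|\nabla f|\le C(f+C)$ there. Given $\varepsilon>0$, the function $f+C$ thus varies by a factor of at most $1+\varepsilon$ on balls of a fixed small radius. Interpolating $e^{-f}$ on such balls yields $|\nabla^jf|\le C_{j,\varepsilon}e^{\varepsilon f}$ for all $j\ge1$ and $\varepsilon>0$. A second interpolation, using $D(s)\le\delta$, gives
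\[
|\nabla^jE|\le\delta^{1-o(1)}e^{f/2}\qquad\text{on }B(x,\rho-2)\cap\{f\le\rho^2/4\}.
\]
Follow a minimising geodesic from $x$. As long as $f\le(1-\varepsilon)\rho^2/4$, the identities \eqref{eq.ids} give $w=w(x)+o(1)$ and $|\nabla f|^2\le f+C$. Hence $f\le r^2/4+C(1+r)$. The condition on $f$ therefore persists up to $r=(1-\varepsilon)\rho$. We conclude that
\[
E=O^*(\omega),\qquad w-w(x)=O^*(\omega),\qquad w(x)\to\Theta .
\]

\emph{The tail.} Let $\chi$ be a Lipschitz cut-off in $r$, rising from $0$ to $1$ over a unit interval at radius $\sqrt{4/5}\,\rho-C$. By (F3), $\nu(\chi>0)\le\delta^{8/5-o(1)}$. Since $\Sc+|\nabla f|^2=\tr E+\frac n2-\Delta_ff$, we obtain
\[
\int\chi(\Sc+|\nabla f|^2)d\nu=\int\Big(\chi\big(\tr E+\tfrac n2\big)+\langle\nabla\chi,\nabla f\rangle\Big)d\nu\le\delta^{8/5-o(1)},
\]
using Cauchy--Schwarz for the term with $\tr E$. The inequality $w\le0$ says that $f\le\Sc+|\nabla f|^2-2\tr E$. With (F2), it follows that
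\[
\int\chi\big(|\Sc|+|\nabla f|^2+|f|+1\big)d\nu\le\delta^{8/5-o(1)}.
\]
Integrating by parts on the remaining region now gives $|\W(s)-w(x)|\le\delta^{1-o(1)}$.

Thus $(M,g,f-\W(s),x)$ is an almost shrinker modelled on $X$. Over all of $M$, we have $\F(g,f-\W(s))=(4\pi)^{n/2}e^{\W(s)}$, and this differs from $\F_i$ by at most $\delta^{8/5-o(1)}$. The two parts of Theorem~\ref{thm.loj} give the two conclusions for large $i$, which is a contradiction.
\end{proof}

Set $\beta=1-\vartheta/2$.

\begin{proposition}[No drift]\label{prop.drift}
Let $a_i\le b_i$. Suppose that the flows rescaled at the times $a_i$ and based at $x_i$ converge to $X$ as in (F4), and that $\int_{a_i}^{b_i+1}D^2ds\to0$. Then $\int_{a_i}^{b_i}D^\beta ds\to0$. Moreover, for each $\eta'>0$ and large $i$, all times in $[a_i,b_i]$ are $\eta'$-close at $x_i$.
\end{proposition}

\begin{proof}
Let $b_i'\le b_i$ be maximal such that all times in $[a_i,b_i')$ are $\eta$-close at $x_i$. It suffices to prove both assertions on $[a_i,b_i']$, since the second one then forces $b_i'=b_i$. We drop the index $i$.

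For $j\ge0$, let $J_j=[a+2jc,a+(2j+2)c]$ and $d_j^2=c^{-1}\int_{J_j}D^2ds$. Choose $s_j$ in the second half of $J_j$ with $D(s_j)\le d_j$, and put $s_{-1}=a$. Choose $\delta_{-1}$ tending to zero so slowly with $i$ that $B(x,\gamma\rho(\delta_{-1}))$ is controlled at time $a$. For those $j\ge0$ with $s_j<b'$, define
\[
\delta_j=\max\{\delta_{j-1}/2,\,d_j\}.
\]
Then $\bar\delta=\max_j\delta_j\to0$ as $i\to\infty$. By Lemma~\ref{lem.step} and induction, $B(x,\gamma\rho(\delta_j))$ is controlled at time $s_j$, and $|\W(s_j)-\Theta|\le\delta_j^{1+\vartheta}$.

We have $\W'=2D^2$ and $\delta_j^2\le\frac14\delta_{j-1}^2+d_j^2$. So for all indices $0\le p\le q$ in our range,
\begin{equation}\label{eq.discrete}
\sum_{j=p}^q\delta_j^2\le C\big(\delta_p^{1+\vartheta}+\delta_q^{1+\vartheta}\big).
\end{equation}
Given $\lambda=2^{-l}\bar\delta$, apply this to the first and last indices with $\delta_j\in(\lambda/2,\lambda]$. It shows that there are at most $C\lambda^{\vartheta-1}$ such indices. Summing over $l\ge0$ gives $\sum_j\delta_j^\beta\le C\bar\delta^{\vartheta/2}$. By H\"older's inequality on each $J_j$ and on the remaining interval of bounded length, $\int_a^{b'}D^\beta ds\to0$.

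Now fix $A<\infty$. For large $i$, the geometry of $B_{\tilde g(s)}(x,2A)$ is bounded to all orders for all $s\in[a,b']$. Indeed, for $s\le s_0$ this is (F4), and for $s\in[s_j,s_{j+1}]$ it follows from pseudolocality applied at $s_{j-1}$. As in Lemma~\ref{lem.step}, $\tilde f$ and its derivatives are then bounded on these balls. Interpolation gives
\begin{equation}\label{eq.speed}
|\nabla^jE|\le C_{j,A}D(s)^\beta\qquad\text{on }B_{\tilde g(s)}(x,2A).
\end{equation}
Integrating \eqref{eq.modified}, we see that on $B_{\tilde g(a)}(x,A)$ the pair $(\tilde g,\tilde f)$ changes by $o(1)$ in every $C^j$ norm during $[a,b']$. This proves the second assertion.
\end{proof}

We can now prove the first main result.

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $a_i\to\infty$ be times along which the flow converges to $X$. By (F1), $\int^\infty D^2ds<\infty$. So Proposition~\ref{prop.drift} applies to every choice of $b_i\ge a_i$. Hence $\int^\infty D^\beta ds<\infty$, and with suitable base points $(M,\tilde g(s),\tilde f(s)-\Theta)$ converges to $X$ as $s\to\infty$.

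Let $K_A(s)$ be the sublevel set $\{\tilde f(s)-\Theta\le A\}$ within the region close to $X$. By \eqref{eq.speed} and \eqref{eq.modified}, for each large $A$ there is $s_A$ such that
\[
K_{A-1}(s)\subseteq K_A(s_A)\subseteq K_{A+1}(s)\qquad\text{for all }s\ge s_A,
\]
and such that $(\tilde g(s),\tilde f(s))$ converges smoothly on $K_A(s_A)$. The union of these sets is open. The limit potential on it is proper, so uniqueness of pointed smooth limits identifies the limit with $(X,\bar g,\bar f+\Theta)$.

Undoing the flow of $-\nabla f$, every sequence of parabolic blow-ups converges smoothly, together with its potentials, to the self-similar flow of $X$. The limit measures have total mass one, so this is also the limit in Bamler's sense.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.cone}]
Along the worldlines of the Ricci flow we have, in rescaled quantities,
\begin{equation}\label{eq.worldline}
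\partial_sf=|\nabla f|^2-\tr E.
\end{equation}
Fix a large $A$, and let $U_t\subseteq M$ be the set $\{f(\cdot,t)-\Theta<A\}$ within the region close to $X$. By \eqref{eq.worldline}, these sets are strictly decreasing for $t\ge t_0$, if $t_0$ is near $T$. Put $U=U_{t_0}$ and $S=\bigcap_tU_t$, a non-empty compact set.

Since $\Sc>0$ on a non-flat shrinker, we have $C^{-1}\le\tau|\Rm|\le C$ on $U_t$, and $\diam_{g(t)}U_t\le C\sqrt\tau$. Smooth convergence of the blow-ups gives \eqref{eq.typeI} at the points of $S$, so $S\subseteq\Sigma_I$. At time $t$, the set $U_{T-\Lambda\tau}\subseteq U$ corresponds to $\varphi_{\log\Lambda}(\{\bar f<A\})$. These sets exhaust $X$ as $\Lambda\to\infty$, so $\nu_t(U)\to1$.

Each $y\in U\setminus S$ lies on $\partial U_t$ for exactly one $t$. At that time, a ball about $y$ of radius comparable to $\sqrt{A\tau}$ is almost Euclidean. If $A$ is large, pseudolocality gives $|\Rm|\le C/\tau$ on $B_{g(t)}(y,\sqrt\tau)\times[t,T)$, together with the corresponding derivative bounds. So $y\notin\Sigma$, and the Type~I bound holds on $U$.

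These bounds are scale invariant and hold up to time $T$. Hence the convergence of the blow-ups extends smoothly to the final time on the ends of $X$, where the self-similar flow becomes the asymptotic cone. The same bounds show that every point of $U_t\setminus S$ is joined to $S$ by a curve of $g(T)$-length at most $C\sqrt\tau$, by summing over dyadic values of $\tau$. So the remaining part of the blow-ups of $g(T)$ shrinks to the vertex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.scal}]
By \cite[Lemma 3.6]{BD2}, $\int d_{g(t)}^2(p,\cdot)d\nu_t\le C\tau$. So $p$ stays in a region corresponding to a fixed compact subset of $X$. Consider the bounded function $F(s)=f(p,t)-\Theta$.

By \eqref{eq.worldline}, for large $s$ the function $F$ can cross a given regular value of $\bar f$ only upwards. Regular values are dense, so $F$ converges. Then \eqref{eq.worldline} and the uniform derivative bounds imply $|\nabla f|(p)\to0$ in the rescaled metric. By \eqref{eq.shrinker}, $\tau\Sc(p,t)\to\lim F$. This limit is a critical value of $\bar f$, and it is positive because $\Sc>0$ on $X$.
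\end{proof}

\section{Ancient Ricci Flows}\label{sec.ancient}

Proposition~\ref{prop.drift} runs forward in time. It nevertheless applies to blow-downs, because Theorem~\ref{thm.loj} bounds the entropy from both sides.

\begin{proof}[Proof of Theorem~\ref{ancientthm}]
Now $s\to-\infty$, and $\int_{-\infty}D^2ds<\infty$. Given any $b_i\to-\infty$, choose $a_i\le b_i$ from a sequence of times along which the blow-downs converge to $X$. Proposition~\ref{prop.drift} shows that the slices at the times $b_i$ converge to $X$. Since $a_i$ can be taken arbitrarily negative, it also shows that $\int_{-\infty}D^\beta ds<\infty$. The rest of the proof of Theorem~\ref{mainthm} applies with the direction of $s$ reversed.

At an ancient Type~I point, \cite[Lemma 4.1]{BD2} gives $\int d_{g(t)}^2(p,\cdot)d\nu_t\le C|t|$. The proof of Corollary~\ref{cor.scal} then applies without further changes.
\end{proof}

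\begin{remark}
Some non-collapsing assumption is needed for a lower bound on $|t|\Sc$ at ancient Type~I points, such as the one in \cite[Theorem 1.11]{BD2}. On the King--Rosenau solution, the points of the equator satisfy \eqref{eq.typeI}, but their curvature decays exponentially as $t\to-\infty$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor.rigid}]
We may base each $X_i$ at a minimum point of its potential. Let $r_i\to\infty$ be the supremum of the radii of controlled balls about this point. Suppose that $r_i$ is finite along a subsequence.

Pseudolocality holds for the self-similar flow of any shrinker \cite{LW1}. As in the proof of Lemma~\ref{lem.step}, it gives bounded geometry on the ball of radius $\rho_i=r_i/\gamma$. So the $X_i$ form an almost shrinker of order $e^{-\rho_i^2/8}$. Part ii) of Theorem~\ref{thm.loj} then contradicts the definition of $r_i$.

Hence, for large $i$, the $X_i$ have uniformly bounded geometry. They therefore form an almost shrinker of order $\delta_i$ for \emph{every} sequence $\delta_i\to0$. If the entropy of $X_i$ differed from $\Theta$ for infinitely many $i$, a sufficiently small choice of $\delta_i$ would contradict part i) of Theorem~\ref{thm.loj}.

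In the same way, Lemma~\ref{lem.obstruction} and the min-max principle show that for $k\ge1$ and large $i$, the $k$-th non-zero eigenvalue of $-\Delta_f$ on $X_i$ is at most $\frac12$. By Bochner's formula, the corresponding $k$ eigenfunctions have parallel gradients. So $X_i$ splits off $\R^k$ \cite{ChZ}.
\end{proof}

\end{document}
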